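\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem*{maintheorem*}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

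\begin{document}

\title{On global realizations of local Galois types of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that finitely many isogeny classes of $g$-dimensional abelian varieties over finite fields can always be obtained by reducing a single abelian variety over a number field if and only if $g$ is odd. The analogous statement for inertial types holds if and only if $g=1$. Assuming the Bombieri--Lang conjecture, every $g$-dimensional isogeny class over a prime field lifts to $\Q$ if and only if $g \leq 3$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

An abelian variety over a number field has a local Galois representation at each finite place. Two problems arise: to classify the local representations, and to decide which collections of them belong to one global variety. This article concerns the second problem.

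At a place of good reduction, the local representation amounts to an isogeny class over the residue field, and Honda--Tate theory \cite{Tate} gives the classification. For elliptic curves with bad reduction, Demb\'el\'e--Freitas--Voight \cite{DFV} listed the inertial types over $\Q_p$, and Castro-Moreno--Florit--Freitas \cite{CFF} treated finite extensions of $\Q_p$. Such lists are applied to global objects, for instance to tell a Frey curve from a newform, so one wants to know whether the data at different places are independent.

In dimension one they are. By approximating Weierstrass coefficients and using local constancy \cite{Kisin}, we can prescribe the local representations of an elliptic curve at any finite set of places of any number field. In particular every type in \cite{DFV} occurs over $\Q$, and types at distinct primes can be combined freely. In higher dimension one might expect the same freedom, at least if the number field is allowed to vary. We will see that this depends on the dimension.

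\subsection{Main result}

Let $X_1,\dots,X_r$ be abelian varieties of dimension $g$ over finite fields $k_1,\dots,k_r$. We call this family \defi{global} if there are a number field $K$, an abelian variety $A$ over $K$, and distinct places $v_1,\dots,v_r$ with residue fields $k_1,\dots,k_r$, such that $A$ has good reduction isogenous to $X_i$ at $v_i$.

An abelian variety is \defi{principally polarizable} if it is isogenous, over its base field, to one with a principal polarization. The \defi{sign} of $X$ is $\eps(X)=(-1)^e$, where $e$ counts, with multiplicity, the simple isogeny factors of $X$ that are not principally polarizable.

By the \defi{Bombieri--Lang conjecture} we mean its weak form: the rational points of a positive-dimensional variety of general type over a number field are not Zariski dense.

The following statement collects Theorems \ref{T:exist}, \ref{T:even}, \ref{T:inertia} and \ref{T:four} and Proposition \ref{P:three}.

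\begin{maintheorem*}
Let $g \geq 1$.
\begin{enumerate}[\upshape(a)]
\item If $g$ is odd, every finite family of $g$-dimensional abelian varieties over finite fields is global. If $g$ is even, every finite family whose members have the same sign is global, but there is a pair that is not global.
\item If $g \geq 2$, there are inertial types over $\Q_2$ and $\Q_{11}$, each arising from a $g$-dimensional abelian variety over $\Q$, that do not occur together for any abelian variety over any number field.
\item If $g \leq 3$, every $g$-dimensional abelian variety over $\F_p$ is isogenous to the reduction of an abelian variety over $\Q$. If $g \geq 4$ and the Bombieri--Lang conjecture holds, this fails for all $p$ in a set of primes of positive density.
\end{enumerate}
\end{maintheorem*}

\begin{table}[h]
\small\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|l|l|l}
Local data & Places & Base field & Always realizable exactly when \\ \hline\hline
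Frobenius polynomials & finitely many & some number field & $g$ is odd \\ \hline
inertial types & finitely many & some number field & $g=1$ \\ \hline
Frobenius polynomial & one & $\Q$ & $g \leq 3$ (under Bombieri--Lang)
\end{tabular}
\caption{\rule{0pt}{2.5ex}Global realization of local data in dimension $g$}
\end{table}

Part (a) is a Honda--Tate theorem for several places at once, and its failure in even dimension is a reciprocity law between Euler factors. For example, an abelian surface over a number field with Frobenius polynomial
\[ T^4+2T^3-T^2+10T+25 \]
at a place of norm $5$ never has Frobenius polynomial $T^4+(1-2q)T^2+q^2$ at a place of odd norm $q$. Thus no newform of weight $2$, trivial character, level prime to $35$ and Hecke field $\Q(\sqrt3)$ has both $a_5=-1\pm2\sqrt3$ and $a_7=\pm3\sqrt3$.

All three parts rest on one observation: a global variety has a polarization, and the kernel of that polarization is visible at every place. We show that a common polarization type is enough for globalization, and then study the types that given local data allow.

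The closest earlier work concerns one place at a time. Howe \cite{Howe95,Howe96} found the obstruction to principal polarizability over a finite field, and Howe--Maisner--Nart--Ritzenthaler \cite{HMNR} made it explicit for surfaces. Our Proposition \ref{P:recip} is a variant of Howe's criterion for ordinary classes, proved here in the form we need. Silverberg--Zarhin \cite{SZ} discovered that inertia can exclude self-dual lattices in the Tate module (see also Howe \cite{Howe01}), and Lemma \ref{L:Q8} is an instance of their construction. The idea of playing many isogenous principally polarized varieties against the Bombieri--Lang conjecture is due to \c{T}urca\c{s} \cite{Turcas}, who applied it to Serre's uniformity question. The case $g \leq 3$ of (c) is a short deduction from known results. The rest of the Main Theorem is, to our knowledge, new.

Only the second half of (c) is conditional. A proof of the Bombieri--Lang conjecture has recently been announced (see \cite[\S 1.4]{Turcas}), but we keep it as a hypothesis. We do not classify the global families of mixed sign in even dimension, and we do not decide whether a single inertial type always occurs over $\Q$.

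\subsection{Outline}

Section \ref{S:back} recalls results on polarizations and proves the globalization criterion. The two halves of (a) occupy sections \ref{S:exist} and \ref{S:recip}. Inertial types are treated in section \ref{S:inertia}, and realization over $\Q$ in section \ref{S:Q}.

\section{Background on polarizations}\label{S:back}

\subsection{Notation}

Homomorphisms, isogenies and polarizations are defined over the base field, and \emph{simple} means simple over that field. A polarization $\lambda$ has degree $\delta(\lambda)^2$ for a positive integer $\delta(\lambda)$. If this is prime to the characteristic, then geometrically $\ker\lambda \simeq (\prod_i \Z/d_i)^2$ with $d_1 \mid \dots \mid d_g$, and $(d_1,\dots,d_g)$ is the \defi{type} of $\lambda$. We write $\Lambda^\vee$ for the dual of a lattice $\Lambda$ under a given bilinear form.

We use the standard classification of hermitian forms for a quadratic extension of $\ell$-adic fields: a form is determined by its rank and its determinant modulo norms. For an unramified extension with uniformizer $\varpi$, the two forms of a given rank are $\langle 1,\dots,1\rangle$ and $\langle 1,\dots,1,\varpi\rangle$. In this case the length of $\Lambda^\vee/\Lambda$, for any integral lattice $\Lambda$, has the same parity as the valuation of the determinant.

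\subsection{Finite fields}

Let $Y$ be simple over $\F_q$, with Frobenius $\pi$. Put $L=\Q(\pi)$ and $D=\End(Y)\otimes\Q$. The field $L$ is totally real or CM, with maximal real subfield $L^+$. The division algebra $D$ has center $L$ and dimension $m^2$ over $L$, where $2\dim Y=m[L:\Q]$. For $\ell \nmid q$, the module $V_\ell Y$ is free of rank $m$ over $L\otimes\Q_\ell$ \cite{Tate}.

\begin{theorem}[Howe \cite{Howe96}]\label{T:Howe}
With this notation, we have the following.
\begin{enumerate}[\upshape(a)]
\item If $Y$ is not principally polarizable, then $L$ is CM, no finite prime of $L^+$ ramifies in $L$, and no inert prime of $L^+$ divides $\pi-\bar\pi$.
\item If $\dim Y$ is odd, then $Y$ is principally polarizable.
\item If $L$ is CM and $D$ is given a Rosati involution, then every totally positive element of $L^+$ is the reduced norm of a positive symmetric element of $D$.
\end{enumerate}
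\end{theorem}

\subsection{Globalization}

We need the following theorem of Moret-Bailly \cite[Th\'eor\`eme 1.3]{MB}. Let $H$ be a smooth geometrically connected variety over a number field $K_0$. For $w$ in a finite set of places, let $\Omega_w \subseteq H(K_{0,w})$ be open and nonempty. Then there are a finite extension $K \supseteq K_0$ in which each $w$ splits completely, and a point of $H(K)$ lying in $\Omega_w$ at every place above each $w$.

\begin{proposition}\label{P:MB}
Suppose that $X_1,\dots,X_r$ have polarizations $\lambda_1,\dots,\lambda_r$ of the same type, of degree $\delta^2$ prime to the characteristic of every $k_i$. Then the family is global.
\end{proposition}

\begin{proof}
Let $H$ be the quasi-projective scheme over $\Z[1/\delta]$ classifying polarized abelian schemes of this type with a linear rigidification \cite[Proposition 7.3]{GIT}. It is a torsor under a projective linear group over the moduli stack. The stack is smooth over $\Z[1/\delta]$ \cite[Theorem 2.4.1]{Oort}, and over $\C$ it is a quotient of the Siegel upper half-space. So $H$ is smooth, with geometrically connected generic fiber.

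By Krasner's lemma there is a number field $K_0$ with distinct places $w_i$ whose completed local rings are the Witt rings $W(k_i)$. Choose a point of $H(k_i)$ above $(X_i,\lambda_i)$, and let $\Omega_i \subseteq H(W(k_i))$ be its set of lifts. This set is open, and it is nonempty by smoothness. The theorem of Moret-Bailly now gives the required variety.
\end{proof}

\section{Good reduction: existence}\label{S:exist}

Here we construct a common polarization type for a given family. The type will be $(1,\dots,1,N)$, where $N$ is a product of auxiliary primes.

\subsection{Setup}

Let $Y$ be simple over $\F_q$, of characteristic $p$. A \defi{rational polarization} is a positive rational multiple of a polarization. A \defi{lattice at $\ell$} is a Frobenius-stable lattice in $V_\ell Y$ if $\ell \neq p$, and a $p$-divisible group over $\F_q$ with a quasi-isogeny to $Y[p^\infty]$ if $\ell=p$.

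Suppose we choose a lattice at every prime, equal to that of $Y$ almost everywhere. These are then the lattices of a variety $Y'$ isogenous to $Y$. A rational polarization that is integral on all of them is a polarization of $Y'$, and its degree is the product of the indices of the lattices in their duals.

For the next two lemmas, suppose that $L$ is CM and let $\mu$ be a rational polarization. Its Rosati involution $\dagger$ is complex conjugation on $L$. So for $\ell \neq p$, the space $V_\ell Y$ is an orthogonal sum of pieces $V_\fl$ indexed by the primes $\fl \mid \ell$ of $L^+$.

\begin{lemma}\label{L:local}
Let $\fl \nmid p$ be a prime of $L^+$.
\begin{enumerate}[\upshape(a)]
\item If $\fl$ splits in $L$, then $V_\fl$ contains a self-dual $\calO_L$-lattice. If all primes of $L^+$ above $p$ split in $L$, there is a self-dual lattice at $p$.
\item If $\fl$ is inert, exactly one of the following holds: $V_\fl$ contains a self-dual $\calO_L$-lattice, or it contains an integral $\calO_L$-lattice of index $(\Nm\fl)^2$ in its dual.
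\end{enumerate}
\end{lemma}

\begin{proof}
In (a), two conjugate idempotents split the space (or the $p$-divisible group up to isogeny) into isotropic parts dual to each other. Take any lattice in the first part, $\calO_L$-stable if $\fl \nmid p$, together with its dual in the second.

In (b), the inverse different of $L_\fl$ over $\Q_\ell$ has a generator $\xi$ with $\bar\xi=-\xi$, because $L_\fl$ is unramified over $L^+_\fl$. The Weil pairing is $\Tr(\xi H)$ for a unique hermitian form $H$, and the two forms define the same duality on $\calO_L$-lattices. The two cases are $H \simeq \langle1,\dots,1\rangle$ and $H \simeq \langle1,\dots,1,\varpi\rangle$.
\end{proof}

In the two cases of (b), we call $\mu$ \defi{even} or \defi{odd} at $\fl$, respectively. It is odd at only finitely many primes, since $T_\ell Y$ is self-dual and $\calO_L$-stable for almost all $\ell$.

\begin{lemma}\label{L:switch}
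Let $S$ be a set of an even number of inert primes of $L^+$, none above $p$. There is a rational polarization $\mu'$ with the following properties.
\begin{enumerate}[\upshape(i)]
\item The parities of $\mu$ and $\mu'$ differ exactly at the primes in $S$.
\item If a prime $\ell$ (possibly $p$) lies below no member of $S$ and $\mu$ has a self-dual lattice at $\ell$, then so does $\mu'$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $\#S$ is even, class field theory gives $\eta \in L^+$ that fails to be a local norm from $L$ exactly at the places in $S$. In particular $\eta$ is totally positive. By Theorem \ref{T:Howe}(c), $\eta=\nrd(a)$ for a positive symmetric $a \in D$. Then $\mu'=\mu a$ is a rational polarization. Passing from $\mu$ to $\mu'$ multiplies $\det H$ by $\eta$, which proves (i).

For (ii), it is enough to write $a=b^\dagger b$ with $b \in (D\otimes\Q_\ell)^\times$, since $b$ then transports the self-dual lattice. We do this at each $\fl \mid \ell$. If $\fl$ splits, the involution exchanges the two factors of $D\otimes_{L^+}L^+_\fl$, and every invertible symmetric element has the required form. Otherwise this algebra is central simple over a local field and has an involution of the second kind, so it is a matrix algebra. The elements $1$ and $a$ then correspond to hermitian forms whose determinants differ by the local norm $\eta$, and these forms are isometric.
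\end{proof}

We say that $\mu'$ is obtained by \defi{switching} $\mu$ at $S$.

\subsection{Result}

Fix a family $X_1,\dots,X_r$. For each simple factor $Y$ of each $X_i$, fix a polarization $\lambda_Y$. After an isogeny, we take $\lambda_Y$ principal whenever $\eps(Y)=1$.

The field generated by $\sqrt{-1}$ and all Frobenius eigenvalues of all the $X_i$ is CM and Galois over $\Q$. Consider the primes $\ell$ that are unramified in this field and have complex conjugation as Frobenius. Discard the characteristics of the $k_i$ and the primes below a prime where some $\lambda_Y$ is odd. Infinitely many primes remain, and we call them \defi{auxiliary}. An auxiliary prime splits completely in each $L^+$, and when $L$ is CM all primes of $L^+$ above it are inert in $L$.

Let $\Sigma$ be a finite set of auxiliary primes, with product $N_\Sigma$. We say that $Y$ \defi{admits} $\Sigma$ if some variety isogenous to $Y$ has a polarization of degree $N_\Sigma^2$.

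\begin{proposition}\label{P:admit}
A simple factor $Y$ admits $\Sigma$ if $(-1)^{\#\Sigma}=\eps(Y)$ or if $\dim Y$ is odd.
\end{proposition}

\begin{proof}
If $L$ is real, then $\lambda_Y$ is principal by Theorem \ref{T:Howe}(a). For $\ell \in \Sigma$, the eigenvalues of Frobenius modulo $\ell$ lie in $\F_\ell$, so $T_\ell Y$ has a stable sublattice of index $\ell$. These sublattices give a polarization of degree $N_\Sigma^2$.

Now let $L$ be CM, and let $S_1$ consist of one prime of $L^+$ above each $\ell \in \Sigma$. By Lemma \ref{L:local}(b), it suffices to find a rational polarization that has a self-dual lattice at every prime outside $\Sigma$ and that, above $\Sigma$, is odd exactly at $S_1$. There are three cases.
\begin{itemize}
\item Suppose $\eps(Y)=1$ and $\#\Sigma$ is even. Switch $\lambda_Y$ at $S_1$.

\item Suppose $\eps(Y)=-1$ and $\#\Sigma$ is odd. By Theorem \ref{T:Howe}(a), every prime of $L^+$ is split or inert. An inert prime above $p$ would divide $\pi\bar\pi$, hence both $\pi$ and $\bar\pi$, which the same theorem forbids. So Lemma \ref{L:local} applies at all primes, including $p$.

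Let $S_0$ be the set of primes where $\lambda_Y$ is odd. If $\#S_0$ were even, switching at $S_0$ would give self-dual lattices everywhere, contrary to $\eps(Y)=-1$. So $\#S_0$ is odd, and we switch $\lambda_Y$ at the disjoint union $S_0 \cup S_1$.

\item Suppose $\dim Y=m[L^+:\Q]$ is odd. Then $\lambda_Y$ is principal by Theorem \ref{T:Howe}(b), so $N_\Sigma\lambda_Y$ has self-dual lattices outside $\Sigma$. It is odd at every prime above $\Sigma$, because $m$ is odd. Switch it at the primes above $\Sigma$ that are not in $S_1$. Their number is $([L^+:\Q]-1)\#\Sigma$, which is even. \qedhere
\end{itemize}
\end{proof}

\begin{theorem}\label{T:exist}
If $g$ is odd, or if $\eps(X_1)=\dots=\eps(X_r)$, then the family is global.
\end{theorem}

\begin{proof}
Choose a set $\Sigma$ of at least $g$ auxiliary primes with $(-1)^{\#\Sigma}=\eps(X_1)$. For each $i$, we distribute $\Sigma$ among the simple factors of $X_i$. First give one prime to each factor of sign $-1$. If $g$ is odd, give the remaining primes to a factor of odd dimension. Otherwise $\eps(X_i)=\eps(X_1)$, so an even number of primes remain, and we give them all to any one factor.

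By Proposition \ref{P:admit}, each factor admits the set it receives. Hence $X_i$ is isogenous to a product with a polarization of degree $N_\Sigma^2$. Since $N_\Sigma$ is squarefree, this polarization has type $(1,\dots,1,N_\Sigma)$ for every $i$. Now apply Proposition \ref{P:MB}.
\end{proof}

\section{Good reduction: a reciprocity law}\label{S:recip}

We next find isogeny classes that constrain the degree of every polarization, and then two classes whose constraints conflict.

\subsection{Setup}

Let $q$ be a power of an odd prime $p$. Let $h \in \Z[x]$ be monic of degree $g$, with all roots in the real interval $(-2\sqrt q,2\sqrt q)$ and with $p \nmid h(0)$. By Honda--Tate theory, $T^gh(T+q/T)$ is the Frobenius polynomial of an ordinary abelian variety $X_h$ over $\F_q$.

Factor $h=\prod_j h_j^{m_j}$ into powers of distinct monic irreducibles. Put $M_j=\Q[x]/(h_j)$ and $M=\prod_j M_j$. Let $\beta \in M$ be the class of $x$, and put $R=\Z[\beta]$. The algebra
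\[ L=M[T]/(T^2-\beta T+q)=\textstyle\prod_j L_j \]
is a product of CM fields. Let $\pi \in L$ be the class of $T$, and put $\theta=\pi-\bar\pi$, so that $\theta^2=\beta^2-4q$. A maximal ideal $\fm \subset R$ is \defi{inert} if $T^2-\beta T+q$ is irreducible over $R/\fm$.

\begin{definition}
The polynomial $h$ is \defi{rigid} if:
\begin{enumerate}[(i)]
\item every $h_j$ has even degree;
\item $h(2\sqrt q)h(-2\sqrt q)=s^2$ for an integer $s>0$; and
\item every place of $M$ above a non-inert maximal ideal of $R$ splits in $L$.
\end{enumerate}
In this case $s^2 \equiv h(0)^2 \pmod p$, and we define $\kappa(h)=\pm1$ by $s \equiv \kappa(h)h(0) \pmod p$.
\end{definition}

\subsection{Result}

The following should be compared with Howe \cite[\S 11]{Howe95}.

\begin{proposition}\label{P:recip}
Let $h$ be rigid, and let $\lambda$ be a polarization of a variety $X$ isogenous to $X_h$. There are integers $n_\fm \geq 0$, indexed by the maximal ideals of $R$, such that
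\[ \delta(\lambda)=\prod_\fm (\Nm\fm)^{n_\fm} \qquad\text{and}\qquad \prod_{\fm\ \textup{inert}}(-1)^{n_\fm}=\kappa(h). \]
\end{proposition}

\begin{proof}
Both Frobenius and $\lambda$ lift to the canonical lift $\widetilde X$ of $X$ over $W(\F_q)$ (see \cite{Deligne,Howe95}). Embed $\overline{\Q}_p$ in $\C$. This determines a place $\fp \mid p$ of the field of algebraic numbers in $\C$.

The lattice $\Lambda=H_1(\widetilde X(\C),\Z)$ is an $R[\pi]$-module. It carries a Riemann form $\psi$ satisfying $\psi(ax,y)=\psi(x,\bar ay)$ for $a \in L$, and $[\Lambda^\vee:\Lambda]=\delta(\lambda)^2$. In an orthogonal basis of $V=\Lambda\otimes\Q \simeq \bigoplus_j L_j^{m_j}$, we can write
\begin{equation}\label{E:psi}
\psi(x,y)=\sum_{j}\sum_{k=1}^{m_j}\Tr_{L_j|\Q}\frac{\eta_{jk}\,x_{jk}\,\bar y_{jk}}{\theta\,h_j'(\beta)}, \qquad \eta_{jk}\in M_j^\times.
\end{equation}
Let $\psi_0$ be the form obtained by replacing every $\eta_{jk}$ by $1$. By Euler's formula for the dual of a monogenic order, applied twice, the trace dual of $\Z[\beta][\pi] \subset L_j$ is generated by $1/(\theta h_j'(\beta))$. So $\psi_0$ has a self-dual $R[\pi]$-lattice.

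Put $\eta=(\prod_k\eta_{jk})_j \in M^\times$. By Hilbert reciprocity, the norm residue symbols of $\eta$ for $L\,|\,M$ have product $1$. We compute them.

\emph{Finite places.} Let $\fm$ have residue characteristic $\ell$. The completion $R_\fm$ contains $W=W(R/\fm)$. On $\Lambda_\fm$, the form $\psi$ is the trace of an alternating $W$-bilinear form. Hence $[\Lambda_\fm^\vee:\Lambda_\fm]=(\Nm\fm)^{2n_\fm}$ for an integer $n_\fm \geq 0$, which gives the first formula. If $\fm$ is not inert, the symbols above $\fm$ are trivial by (iii).

Suppose $\fm$ is inert. Then $R_\fm[\pi]$ is local and \'etale of degree $2$ over $R_\fm$. So it equals $R_\fm\otimes_W W'$, where $W'$ is the unramified quadratic extension of $W$. Let $F \subset F'$ be the fraction fields of $W \subset W'$, and put $M_\fm=R_\fm[1/\ell]$. By functoriality of the norm residue symbol, the product of the symbols above $\fm$ is $(-1)^{\nu}$, where $\nu$ is the valuation of $\Nm_{M_\fm|F}(\eta)$.

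Choose a unit $\xi \in W'$ with $\bar\xi=-\xi$. On $V_\fm$, write $\psi=\Tr_{F'|\Q_\ell}(\xi H)$ and $\psi_0=\Tr_{F'|\Q_\ell}(\xi H_0)$, with $H$ and $H_0$ hermitian over $F'$. By \eqref{E:psi}, $\det H=\Nm_{M_\fm|F}(\eta)\det H_0$. The valuation of $\det H_0$ is even, since $H_0$ has a self-dual $W'$-lattice. The valuation of $\det H$ has the parity of the $W'$-length of $\Lambda_\fm^\vee/\Lambda_\fm$, which is $n_\fm$. Thus the places above $\fm$ contribute $(-1)^{n_\fm}$.

\emph{Real places.} Let $\sigma$ be a real embedding of $M_j$. As $\sigma(\beta)$ is a $\fp$-unit, exactly one extension $\varphi_\sigma \colon L_j \to \C$ has $\varphi_\sigma(\pi) \equiv 0 \pmod\fp$. Frobenius is zero on the tangent space of $X$, so its eigenvalues on the tangent space of $\widetilde X$ are $\fp$-adic non-units. The complex structure on the $\sigma$-part of $V\otimes\R$ is therefore the one defined by $\varphi_\sigma$.

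The form $\psi(ix,x)$ is definite, say of sign $c$. By \eqref{E:psi}, $\sigma(\eta_{jk})$ has the sign of the real number
\[ c\,i\,h_j'(\sigma\beta)/\varphi_\sigma(\theta). \]
Multiply over the $g_j=\deg h_j$ embeddings $\sigma$. Since $g_j$ is even, $(ci)^{g_j}=(-1)^{g_j/2}$. The product of the $h_j'(\sigma\beta)$ also has sign $(-1)^{g_j/2}$, because these values alternate in sign. So the product of all the real symbols is the sign of the real number
\[ \Theta=\prod_j\prod_\sigma\varphi_\sigma(\theta)^{m_j}. \]
We have $\Theta^2=h(2\sqrt q)h(-2\sqrt q)=s^2$. Moreover $\varphi_\sigma(\theta)\equiv-\sigma(\beta) \pmod\fp$, so $\Theta\equiv h(0) \pmod p$. Hence $\Theta=\kappa(h)s$, and the real places contribute $\kappa(h)$. The second formula follows.
\end{proof}

\subsection{Explicit realization}

For odd $q$, put $h_q^+=x^2-4q+1$. For $q=5$, put also $h^-=x^2+2x-11$, whose roots are $-1\pm2\sqrt3$. These polynomials are irreducible, and they correspond to the two Frobenius polynomials in the introduction.

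\begin{theorem}\label{T:even}
Let $g=2n$, and let $q$ be an odd prime power. The varieties attached to $h^-(h_5^+)^{n-1}$ over $\F_5$ and to $(h_q^+)^n$ over $\F_q$ do not form a global family.
\end{theorem}

\begin{proof}
Let $\chi$ be the completely multiplicative function with $\chi(2)=-1$ and $\chi(\ell)=(-1)^{(\ell-1)/2}$ for odd primes $\ell$. Let $h$ be either polynomial in the statement. We have
\[ \beta^2-4q=-1 \ \text{ if } h_q^+(\beta)=0, \qquad \beta^2-20=-\Bigl(\frac{\beta+5}{2}\Bigr)^2=-(2\pm\sqrt3)^2 \ \text{ if } h^-(\beta)=0. \]
Both elements are units of norm $1$, so $s=1$. It also follows that $T^2-\beta T+q$ is separable modulo every $\fm$, so (iii) holds by Hensel's lemma. Thus $h$ is rigid.

If $\Nm\fm$ is odd, the same identities show that $\fm$ is inert exactly when $-1$ is not a square in $R/\fm$. If $\Nm\fm$ is even, then $R/\fm=\F_2$ and $\beta\equiv1$, so $\fm$ is inert. In all cases, $\fm$ is inert if and only if $\chi(\Nm\fm)=-1$. Proposition \ref{P:recip} therefore says that
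\[ \chi(\delta(\lambda))=\kappa(h) \]
for every polarization $\lambda$ in the isogeny class. Now $h_q^+(0)\equiv1 \pmod p$ and $h^-(0)\equiv-1 \pmod 5$. So $\kappa=-1$ for the first class and $\kappa=1$ for the second.

A polarization of a global variety would reduce to polarizations of equal degree in both classes. This is a contradiction.
\end{proof}

When $q$ is prime, each of the two classes separately occurs over $\Q$, by Proposition \ref{P:three} applied to its two-dimensional factors.

\section{Inertial types}\label{S:inertia}

With bad reduction allowed, polarizations give an obstruction in odd dimension as well.

\subsection{Setup and statement of result}

The \defi{inertial type} of an abelian variety over a $p$-adic field is the restriction to inertia of its Weil--Deligne representation, together with the monodromy operator. Our examples have potentially good reduction. So the type is just the action of inertia on $V_\ell$, which has finite image and a character independent of $\ell \neq p$. We take $\ell=3$ and use three kinds of building block.

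\begin{itemize}
\item For $n\in\{5,7\}$ and $p\in\{2,11\}$, let $J_{n,p}$ be the Jacobian of $y^2+y=px^n$. Over $\Q_p(p^{1/n})$ this curve becomes $y^2+y=x^n$, which has good reduction. Inertia at $p$ thus acts through a tame cyclic group of order $n$, and the characteristic polynomial of a generator is the $n$th cyclotomic polynomial. This is irreducible modulo $3$, of degree $4$ or $6$.

\item Let $E$ be an elliptic curve over $\Q$ whose inertial type $\tau_E$ at $2$ has image the quaternion group $Q_8$, for example the curve \textsf{96a1} \cite[\S 6]{DFV}. Let $B$ be the kernel of the trace map $\Res_{\Q(2^{1/3})|\Q}E \to E$. The type of the surface $B$ at $2$ is $\tau_E\otimes\rho$, where $\rho$ is the faithful two-dimensional rational representation of the tame quotient of order $3$.

\item For odd $m \geq 3$, put $\varpi=2^{1/m}$. Let $C_m$ be the Weil restriction from $\Q(\varpi)$ to $\Q$ of the quadratic twist of $E$ by $1+\varpi$. Let $C_1$ be an elliptic curve over $\Q$ with good reduction at $2$.
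\end{itemize}

For $g \geq 2$, define $g$-dimensional abelian varieties over $\Q$ by
\[ (A_1,A_2)=\begin{cases}
\bigl(B\times J_{5,2}^{(g-2)/2},\ J_{5,11}^{g/2}\bigr), & \text{if $g$ is even;}\\[2pt]
\bigl(B\times C_{g-2},\ J_{7,11}\times J_{5,11}^{(g-3)/2}\bigr), & \text{if $g$ is odd.}
\end{cases} \]

\begin{theorem}\label{T:inertia}
Let $K$ be a number field with places $v_1,v_2$ whose completions are $\Q_2$ and $\Q_{11}$. No abelian variety over $K$ has the inertial type of $A_1$ at $v_1$ and that of $A_2$ at $v_2$.
\end{theorem}

\subsection{The types at 2}

Write $P \subset I$ for the wild inertia and inertia groups of $\Q_2$. Note that $P$ maps onto $Q_8$ under $\tau_E$.

\begin{lemma}\label{L:Q8}
No $I$-stable lattice in $V_3B$ has a perfect $I$-invariant alternating form.
\end{lemma}

\begin{proof}
Put $U=T_3E$. The image of $\Z_3[P]$ in $\End(U)$ is the whole matrix ring. So a stable lattice has the form $U\otimes U'$, where $U'$ has rank $2$ and $I$ acts on $U'$ through $\rho$. An invariant alternating form on it is the product of the Weil pairing on $U$ with an invariant symmetric form $b$ on $U'$.

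Now $U'$ is free of rank one over $\Z_3[\zeta_3]$, so $b(x,y)=c\Tr(x\bar y)$ for some $c \in \Q_3$. Its determinant $3c^2$ is not a unit.
\end{proof}

\begin{lemma}\label{L:Cm}
For odd $m \geq 3$, the $I$-module $C_m[3]$ is irreducible, and $V_3C_m|_P$ does not contain $\tau_E|_P$.
\end{lemma}

\begin{proof}
We have $V_3C_m|_P \simeq \bigoplus_{\zeta^m=1}\tau_E\otimes\chi_\zeta$, where $\chi_\zeta$ is the quadratic character attached to $1+\zeta\varpi$. The group $I$ permutes these summands transitively. We claim that they are pairwise nonisomorphic.

A character of $P$ that fixes $\tau_E|_P$ under twisting factors through $Q_8$, so it is invariant under conjugation by $I$. On the other hand, let $F=\Q_2^{\textup{un}}(\varpi)$. Quadratic characters of $F$ are determined by their restrictions to $P$. The map $1+u\varpi \mapsto u \bmod \varpi$ is a homomorphism on the principal units of $F$, and it kills those that are squares. A generator of tame inertia multiplies its value by a primitive $m$th root of unity. For $\zeta\neq\zeta'$, its value at $(1+\zeta\varpi)(1+\zeta'\varpi)$ is $\zeta+\zeta' \neq 0$. So $\chi_\zeta\chi_{\zeta'}$ is not $I$-invariant, which proves the claim.

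In particular no summand has an $I$-invariant isomorphism class, so none is $\tau_E|_P$. Since $P$ acts through a $2$-group, the summands remain irreducible and distinct modulo $3$. By transitivity, $C_m[3]$ is irreducible.
\end{proof}

\subsection{Proof of theorem}

\begin{proof}[Proof of Theorem \textup{\ref{T:inertia}}]
Suppose $A$ has both types. A polarization gives a symplectic form on $V_3A$. The Galois group of $K$ preserves this form up to units, and inertia at $v_1$ preserves it exactly.

Let $\Lambda$ be maximal among the Galois-stable lattices on which the form is integral. Then $3\Lambda^\vee\subseteq\Lambda$. Indeed, if $\Lambda^\vee/\Lambda$ had exponent $3^k$ with $k\geq2$, then $\Lambda+3^{k-1}\Lambda^\vee$ would be a larger such lattice. Put $a=\dim_{\F_3}\Lambda^\vee/\Lambda$.

First work at $v_1$. The projector onto the $\tau_E|_P$-isotypic part is self-adjoint and lies in the image of $\Z_3[P]$. It gives an orthogonal decomposition $\Lambda=\Lambda_1\oplus\Lambda_2$. Here $\Lambda_1\otimes\Q_3\simeq V_3B$ as $I$-modules, since the other factors of $A_1$ do not contain $\tau_E|_P$.

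The dimension of $\Lambda_1^\vee/\Lambda_1$ is $0$, $2$ or $4$. In the first case the form is perfect on $\Lambda_1$, and in the last case one third of the form is perfect. By Lemma \ref{L:Q8}, the dimension is $2$.

If $g$ is even, every composition factor of $\Lambda_2^\vee/\Lambda_2$ has dimension $4$. If $g$ is odd, then $\Lambda_2^\vee/\Lambda_2$ has dimension $0$ or $2g-4$: this follows from Lemma \ref{L:Cm} for $g\geq5$, and from evenness of the dimension for $g=3$. Therefore
\[ a\equiv2 \pmod 4 \ \text{ if $g$ is even}, \qquad a\in\{2,2g-2\} \ \text{ if $g$ is odd}. \]

Now work at $v_2$. The Galois modules $\Lambda^\vee/\Lambda$ and $\Lambda/3\Lambda^\vee$ have dimensions $a$ and $2g-a$. Their composition factors under inertia have dimension $4$ if $g$ is even, and dimension $4$ or $6$ if $g$ is odd. So $4 \mid a$ in the first case, and neither $a$ nor $2g-a$ equals $2$ in the second. Both conclusions contradict what we found at $v_1$.
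\end{proof}

\section{Realization over \texorpdfstring{$\Q$}{Q}}\label{S:Q}

We finish by fixing the number field and prescribing a single place.

\subsection{Dimension at most three}

\begin{proposition}\label{P:three}
Let $v$ be a finite place of a number field $K$, with residue field $k$. Every abelian variety $X$ over $k$ of dimension at most $3$ is isogenous to the reduction at $v$ of an abelian variety over $K$.
\end{proposition}

\begin{proof}
We may assume that $X$ is simple. If $X$ is not principally polarizable, it is a surface by Theorem \ref{T:Howe}(b). By \cite[Theorem 3]{HMNR}, it is then isogenous to the kernel of the trace $\Res_{k'|k}E\to E$, where $E$ is an elliptic curve over $k$ and $[k':k]=3$. Lift $E$ to $K$, and make the same construction with a cubic extension of $K$ in which $v$ is inert.

Otherwise we may assume that $X$ has a principal polarization. Galois permutes its geometrically indecomposable factors, and it does so transitively because $X$ is simple. Hence $X=\Res_{k'|k}Z$, with $Z$ principally polarized and geometrically indecomposable. By Oort--Ueno \cite{OU} and Serre's form of the Torelli theorem \cite[Appendix]{Lauter}, $Z$ or its quadratic twist is the Jacobian of a smooth curve over $k'$ of genus at most $3$.

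This curve is a plane quartic or has an equation $y^2+f_1(x)y=f_2(x)$. Choose $K'\supseteq K$ of degree $[k':k]$ in which $v$ is inert, and lift the coefficients to $K'$. Take the Jacobian, twist it if necessary by a quadratic extension inert above $v$, and restrict scalars to $K$.
\end{proof}

\subsection{Polarizations over number fields}

Let $\mathcal A_g(n)$ be the fine moduli space over $\Q(\zeta_n)$ of principally polarized abelian varieties of dimension $g$ with symplectic level $n$ structure.

\begin{theorem}[Brunebarbe, Abramovich--Voloch, Abramovich]\label{T:unif}
Assume the Bombieri--Lang conjecture, and let $n>12g$. For number fields $K\supseteq\Q(\zeta_n)$, the cardinality of $\mathcal A_g(n)(K)$ is bounded in terms of $g$, $n$ and $[K:\Q]$.
\end{theorem}

\begin{proof}
Every subvariety of $\mathcal A_g(n)$ is of general type \cite{Brun}. For a variety with this property the bound is \cite[Theorem 1.7]{AV}, whose geometric hypothesis was proved in \cite{Abr}. See \cite[Lemma 2.2]{Turcas} for this deduction, written there for $g=2$.
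\end{proof}

\begin{proposition}\label{P:bound}
Assume the Bombieri--Lang conjecture. For all $g,d \geq 1$ there is a constant $c(g,d)$ with the following property. Every $g$-dimensional abelian variety $A$ over a number field $K$ of degree at most $d$ is isogenous to one with a polarization whose degree has no prime factor greater than $c(g,d)$.
\end{proposition}

\begin{proof}
By taking products, we may assume that $A$ is simple. Let $\lambda$ be a polarization of $A$ of least degree, and let $e$ be the exponent of $\ker\lambda$. Fix a prime $n>96g$, depending only on $g$. Let $\ell\nmid2n$ be a prime dividing $e$, and write $e=\ell^ke'$ with $\ell\nmid e'$. We must bound $\ell$.

We use Zarhin's construction \cite{Zarhin}. A quaternion $u$ with integer coordinates acts on $A^4$ through its regular representation, and $u^{\mathsf t}u=\nrd(u)$. If $\nrd(u)\equiv-1 \pmod e$, the graph
\[ \Gamma_u=\{(x,ux) : x\in(\ker\lambda)^4\} \]
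is maximal isotropic in the kernel of the product polarization $\lambda^8$ of $A^8$. So $\lambda^8$ descends to a principal polarization $\mu_u$ on $Z_u=A^8/\Gamma_u$.

The congruence $\nrd(u)\equiv-1$ is solvable modulo $e'$ by the four squares theorem. Modulo $\ell$ it has $\ell^3-\ell$ solutions, and each lifts modulo $\ell^k$. So we can choose $\ell^3-\ell$ solutions $u$ modulo $e$ that agree modulo $e'$ and are distinct modulo $\ell$. The groups $\Gamma_u$ are distinct, because $\ker\lambda$ has a point of order $\ell$. They all have the same prime-to-$\ell$ part $\Gamma$.

Each $Z_u$ is the quotient of $Z=A^8/\Gamma$ by an $\ell$-group, and all the $\mu_u$ pull back to the same polarization of $Z$. A symplectic basis of $Z[n]$ therefore gives a level $n$ structure on every $Z_u$. We obtain points of $\mathcal A_{8g}(n)$ over the single field $K(Z[n])$, whose degree is at most $d\cdot\#\GL_{16g}(\F_n)$. By Theorem \ref{T:unif}, at most $U=U(g,d)$ of these points are distinct.

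If $u$ and $u'$ give the same point, the resulting isomorphism $Z_u\to Z_{u'}$ is defined over $K$. Indeed, on $n$-torsion it is the Galois-equivariant identification through $Z[n]$, and an isomorphism of polarized varieties is determined by its effect on $n$-torsion. Hence there is one principally polarized variety $(Z_0,\mu)$ over $K$ that receives at least $(\ell^3-\ell)/U$ isogenies $f \colon A^8\to Z_0$ with distinct kernels and with $f^*\mu=\lambda^8$.

Each such $f$ is an $8$-tuple of elements $\iota\in\Hom(A,Z_0)$ with $\iota^*\mu=\lambda$. We claim that two such elements $\iota,\iota'$ that are congruent modulo $3$ are equal. If not, $j=(\iota-\iota')/3$ is nonzero, so it has finite kernel because $A$ is simple. Then $j^*\mu$ is a polarization, and the parallelogram law gives
\[ 9\,j^*\mu+(\iota+\iota')^*\mu=4\lambda. \]
The second term is positive semidefinite, so $\deg j^*\mu\leq(4/9)^{2g}\deg\lambda$. This contradicts the choice of $\lambda$ and proves the claim.

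The rank of $\Hom(A,Z_0)$ is at most $32g^2$. We conclude that $\ell^3-\ell\leq3^{256g^2}U$.
\end{proof}

\subsection{Explicit realization}

Over prime fields there is no such bound, as we now show unconditionally.

\begin{proposition}\label{P:family}
Let $g\geq4$ and $c\geq3$. For all $p$ in a set of primes of positive density, there is a $g$-dimensional isogeny class over $\F_p$ in which the degree of every polarization has a prime factor greater than $c$.
\end{proposition}

\begin{proof}
Let $w=2t-1$ be the product of the odd primes up to $c$. Let $p>(t+2)^2$ be a prime with
\begin{equation}\label{E:cong}
p\equiv1 \pmod 3, \qquad 16p\equiv9 \pmod\ell \quad\text{for all primes } 5\leq\ell\leq c.
\end{equation}
These primes have positive density by Dirichlet's theorem. Put $z(x)=(x-t)(x-t+1)$ and $\gamma(x)=2x-w$, so that $\gamma^2=4z+1$. Define
\begin{equation}\label{E:h}
h=(x^2-4p+4)\,z+1=(x^2-4p)\,z+\gamma^2.
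\end{equation}

The values of $h$ at $-2\sqrt p$, $t-2$, $t$, $t+1$, $2\sqrt p$ alternate in sign, so its four roots lie in $(-2\sqrt p,2\sqrt p)$. It is irreducible, because $h\equiv x^4+x^3+1 \pmod 2$. By \eqref{E:h},
\begin{equation}\label{E:s}
h(2\sqrt p)h(-2\sqrt p)=(16p-w^2)^2, \qquad h(0)\equiv w^2\not\equiv0 \pmod p.
\end{equation}

Next we examine the maximal ideals $\fm$ of $R=\Z[\beta]$. By \eqref{E:h}, $z(\beta)$ is a unit of $R$, and
\[ \beta^2-4p=-z(\beta)\bigl(\gamma(\beta)/z(\beta)\bigr)^2. \]
Suppose $\Nm\fm$ is odd. If $-z(\beta)$ is a square in $R/\fm$, then $\beta^2-4p$ is a square in $R_\fm$. In that case $\fm$ is not inert, and all places above it split. If $-z(\beta)$ is not a square, then $\gamma(\beta)\notin\fm$, since otherwise $-z(\beta)\equiv1/4$. In that case $\fm$ is inert.

Suppose $\Nm\fm$ is even. Then $R/\fm=\F_{16}$, and $1/\beta$ is a root of $x^4+x+1$, so it has trace $0$. Hence $T^2+\beta T+1$ has two distinct roots in $\F_{16}$. So $\fm$ is not inert, and the places above it split.

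Thus $h$ is rigid, and $\kappa(h)=-1$ by \eqref{E:s}. We claim that no inert $\fm$ has residue characteristic $\ell\leq c$. The case $\ell=2$ has just been treated. For odd $\ell \leq c$ we have $z\equiv x^2-1/4$, so
\[ h\equiv z^2+(17/4-4p)z+1 \pmod\ell. \]
If $\ell\geq5$, then \eqref{E:cong} gives $h\equiv(z+1)^2$, so $-z(\beta)\equiv1$ is a square. If $\ell=3$, then $h\equiv(z-1)^2$. In that case $-z(\beta)\equiv-1\equiv\beta^2$, which is again a square. This proves the claim.

By Proposition \ref{P:recip}, every polarization in the class of $X_h$ has $n_\fm>0$ for some inert $\fm$. This settles the case $g=4$.

For $g>4$, take $X_h\times E^{g-4}$, where $E$ is an elliptic curve over $\F_p$ of trace $t$. Let $X$ be any variety in this class, with Frobenius $\pi$ and Verschiebung $\bar\pi$. Since $h(t)=1$, the endomorphism $h(\pi+\bar\pi)$ of $X$ is idempotent. It is also fixed by every Rosati involution. So $X$ and each of its polarizations split as a product, with one factor isogenous to $X_h$. The case $g=4$ applies to that factor.
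\end{proof}

\begin{theorem}\label{T:four}
Assume the Bombieri--Lang conjecture, and let $g\geq4$ and $d\geq1$. For all $p$ in a set of primes of positive density, some $g$-dimensional abelian variety over $\F_p$ is not isogenous to the reduction, at a place of norm $p$, of any abelian variety over any number field of degree at most $d$.
\end{theorem}

\begin{proof}
Apply Proposition \ref{P:family} with $c=\max(3,c(g,d))$. Good reduction is invariant under isogeny, and polarizations keep their degree under reduction. So a lift would contradict Proposition \ref{P:bound}.
\end{proof}

\end{document}
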